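\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\CC}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}\newcommand{\s}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Div}{\mathrm{Div}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hck}{\mathrm{Hck}}\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Eis}{\mathrm{Eis}}
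\newcommand{\CT}{\mathrm{CT}}\newcommand{\Num}{\mathrm{Num}}\newcommand{\WD}{\mathrm{WD}}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cind}{c-Ind}

\title{Independence of $\ell$ for the cohomology of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the individual cohomology groups of local Shimura varieties, with their actions of two $p$-adic groups and of the Weil--Deligne group, do not depend on $\ell$, the case $\ell=p$ included. This is proved at every parahoric level for every quasi-split group, and more generally on every Bernstein component whose supercuspidal support has an elliptic parameter. It is proved at all levels for general linear, unitary and odd special orthogonal groups, and for $\mathrm{GSp}_4$.
\end{abstract}
\maketitle
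\tableofcontents

\section{Introduction}
Let $(G,[b],\{\mu\})$ be a local Shimura datum over a finite extension $E$ of $\Q_p$, and let $\{\Sht_K\}$ be its tower of local Shimura varieties. Kim \cite{Kim} constructed this tower for unramified data of Hodge type, and Scholze and Weinstein \cite{SW} did so in general. In the programme of Rapoport and Viehmann \cite{RV}, its purpose is to produce the representations
\[
H^i_\ell:=\varinjlim_K H^i_c(\Sht_{K,C},\overline\Q_\ell)\otimes_{\iota}\CC
\]
of $G(E)\times J_b(E)\times\WD$. Here $C$ is a completed algebraic closure of $E$, $\iota$ is an isomorphism $\overline\Q_\ell\cong\CC$, and $\WD$ is the Weil--Deligne group of the reflex field. For $\ell=p$ one uses Hyodo--Kato cohomology instead (see \S\ref{ss:main}). These representations should be governed by the local Langlands correspondence, so they ought not to depend on $(\ell,\iota)$.

In this paper we prove this in many cases, without computing the representations. Say that a Bernstein component with supercuspidal support $(L_0,\sigma)$ has \emph{elliptic support} if the Fargues--Scholze parameter of $\sigma$ factors through no proper parabolic subgroup of the $L$-group of $L_0$.

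\begin{thm*}[\ref{thm:main}]
Assume that $G$ is quasi-split or has connected centre. Let $\s$ be a Bernstein component of $G(E)$ or of $J_b(E)$, and assume one of the following:
\begin{enumerate}
\item $\s$ has elliptic support;
\item $G$ is an inner form of $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{SO}_{2n+1}$ or $\mathrm{GSp}_4$.
\end{enumerate}
Then for every $i$ the isomorphism class of the $\s$-part of $H^i_\ell$, as a representation of $G(E)\times J_b(E)\times\WD$, is independent of $(\ell,\iota)$, where $\ell$ runs over all primes.

In particular, if $G$ is any quasi-split group and $K$ contains a pro-$p$ Iwahori subgroup, then the whole of $H^i_c(\Sht_{K,C})$ is independent of $(\ell,\iota)$.
\end{thm*}

Nothing is semisimplified here, and there is no condition on $p$, $b$ or $\mu$. The last assertion covers the generic fibres of all the formal schemes of \cite{Kim}, such as those for $\mathrm{GSp}_{2g}$ and $\mathrm{GSpin}_n$, as well as the local Shimura varieties of types $E_6$ and $E_7$. We do not obtain every component of every group. For the remaining components the statement is reduced to expected properties of the classical local Langlands correspondence (Proposition~\ref{prop:LLC}). Case (2) is deduced in this way, so it relies on the endoscopic classification; case (1) does not.

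For the Lubin--Tate and Drinfeld towers and $\ell\ne p$, the cohomology was computed by Boyer \cite{Boy} and Dat \cite{Dat}. Colmez, Dospinescu and Nizio\l{} \cite{CDN} treated $\ell=p$ for the Drinfeld tower of dimension one. For other groups, the known cases of the Kottwitz conjecture \cite{HKW,Ham,Pen} concern alternating sums or supercuspidal parameters. The closest earlier work, and our foundation, is that of Scholze \cite{Sch1,Sch2}. He carried the constructions of \cite{FS} over to motivic sheaves and deduced that the $L$-parameters are independent of $\ell$. A motive, however, controls only alternating sums. Even the Betti numbers of an open variety over a finite field are not known to be independent of $\ell$, because numerically trivial correspondences might act nontrivially on cohomology.

We rule out such correspondences for the motives at hand. The weight complex, taken modulo numerical equivalence, gives one more realisation of motives, on which the Tannakian group of numerical motives acts. We show that its identity component acts, up to Tate twists, through a single character on the part of the motive of $\Sht_K$ belonging to a pair of Bernstein components (Theorem~\ref{thm:chi}). For such motives homological and numerical equivalence agree, and all realisations are isomorphic to the numerical one.

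Theorem~\ref{thm:chi} is proved by induction on Levi subgroups. Elliptic parameters are handled by the spectral action. The main step is a motivic geometric lemma (Proposition~\ref{prop:geom}): constant terms of geometric Eisenstein series are built from Eisenstein series, constant terms and Hecke operators of smaller groups. It is modelled on the geometric lemma of Bernstein and Zelevinsky and on the geometry of Eisenstein series in \cite{BG}. The $\ell$-adic Eisenstein functors on the Fargues--Fontaine curve were studied in \cite{HI,HHS}.

\subsection*{Structure of the paper}
We collect the facts we need about motivic sheaves in \S\ref{s:prelim}, and state the main results in \S\ref{s:statements}. The geometry is done in \S\ref{s:CT} and the induction in \S\ref{s:induction}. In \S\ref{s:coh} we pass to cohomology, using a proposition on numerical motives whose proof is postponed to \S\ref{s:num}.

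\section{Definitions and preliminaries}\label{s:prelim}
\subsection{Notation}
Let $k$ be the residue field of $C$. We use the objects of \cite{FS}, all over $k$: the curves $X_S$, the spaces $\Div^d$, the stacks $\Bun_H$, and over $\Div^1$ the spaces $\Gr_H=LH/L^+H$ and $\Hck_H=[L^+H\backslash\Gr_H]$. We write $t^\mu=\mu(\xi)$, where $\xi$ is a local equation of the leg. A positive loop group acting on a bounded space is tacitly replaced by a sufficiently large finite-dimensional quotient.

From now on $G$ is quasi-split. The groups in the introduction are of the form $G_b$ with $b\in B(G)$ basic. Let $T$ be the centraliser of a maximal split torus, and $W_0$ the relative Weyl group. Parabolic and Levi subgroups of $G$ are defined over $E$ and contain $T$. Let $i_b:\Bun_G^b\to\Bun_G$ denote the strata.

A \emph{block} $\s$ of $G$ consists of an element $b\in B(G)$ and a Bernstein component of $G_b(E)$. We write $D(\s)$ for its derived category, and $\s^\vee$ for the contragredient block. We call $\s$ \emph{supercuspidal} if $b$ is basic and the component is supercuspidal, and \emph{induced} otherwise. A supercuspidal block with elliptic support is called \emph{elliptic}. By \cite[Theorem~I.9.6, \S IX.7]{FS}, this notion is well defined and stable under $\s\mapsto\s^\vee$, and no member of an induced block has an elliptic parameter in ${}^LG$.

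An object or a functor is \emph{built from} a given family if it lies in the smallest stable subcategory which contains the family and is closed under colimits, retracts and Tate twists.

\subsection{Review on motivic sheaves}
Let $D(Y)$ be the category of Berkovich motives with complex coefficients on a small v-stack $Y$, with unit $\one$, and put $\cM=D(\Spd k)$. We use the following results of Scholze.
\begin{enumerate}
\item[(M1)] $D$ is a six-functor formalism with v-descent, excision and $\mathbb A^1$-invariance, in which isomorphisms are detected at geometric points. The category $\cM$ is Voevodsky's category of motives over $k$. (See \cite{Sch1} and \cite[\S2]{Sch2}.)
\item[(M2)] We have $D(\Bun_G^b)=D(G_b(E))\otimes\cM$. An object of $D(\Bun_G)$ is compact if and only if its restrictions to the strata are compact and almost all zero. Moreover $D(\Bun_G\times Y)=D(\Bun_G)\otimes_\cM D(Y)$. (See \cite[\S3]{Sch2}.)
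\item[(M3)] $D(\Div^1)$ is the category of Weil--Deligne representations with coefficients in $\cM$. The forgetful functor $\Psi$ is pull-back to $\Spd C$ followed by nearby cycles. Since $\Div^1$ is proper, its $R\Gamma_c$ is Weil--Deligne cohomology. (See \cite[\S\S2,4]{Sch2}.)
\end{enumerate}
All our stratifications are defined by conditions on points of rank one, so excision applies to them.

A \emph{kernel} for $G$ is an object $\cK\in D(\Hck_G)$ with bounded support. It defines a Hecke operator $T_\cK:D(\Bun_G)\to D(\Bun_G\times\Div^1)$, and we put $\bar T_\cK=\Psi\circ T_\cK$. An object of $D(\Spd C)$ is \emph{Tate} if it is built from $\one$. A kernel is \emph{Tate} if its stalks at the $C$-points $t^\mu$ are Tate.
\begin{enumerate}
\item[(M4)] The Satake sheaves $\cS_\mu$ are Tate kernels, and their Hecke operators preserve compact objects. After a base change of $\cM$ which trivialises the Tate twist, the functors $\bar T_{\cS_\mu}$ are the functors $T_V$, $V\in\mathrm{Rep}(\widehat G)$, of a spectral action of $\mathrm{Perf}(Z^1/\widehat G)$, where $Z^1$ is the complex scheme of $L$-parameters. The resulting map from $\cO(Z^1)^{\widehat G}$ to the Bernstein centre of $G_b(E)$ is that of \cite{FS}. (See \cite[\S\S5--6]{Sch2}.)
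\end{enumerate}

For a parabolic $P$ with Levi factor $M$, the maps $\Bun_M\xleftarrow{q}\Bun_P\xrightarrow{p}\Bun_G$ give $\Eis_P=p_!q^*$ and $\CT_P=q_!p^*$. These functors are transposes of each other for the pairing
\[\langle F,F'\rangle=R\Gamma_c(\Bun_G,F\otimes F').\]
If $\cK$ is Tate, then the transpose of $\bar T_\cK$ is $\bar T_{\cK'}$, where $\cK'$ is the Tate kernel obtained by reversing modifications.

A basis of the characters $G\to\mathbb G_m$ gives a map $\Bun_G\to\Bun_{\mathbb G_m}^r\to[*/\Z^r]$. Let $\cL$ be the pull-back of the regular representation of $\Z^r$ to $\Bun_G$, or to any $\Bun_M$. Tensoring with $\cL$ preserves every block and commutes with $\Eis_P$ and $\CT_P$. It also commutes with $\bar T_\cK$, since over $C$ a modification of given type twists each of the $r$ line bundles by a fixed line bundle. We will use repeatedly that
\begin{equation}\label{eq:gen}
\text{if $\s$ is supercuspidal and $0\ne X\in D(\s)$, then $X\otimes\cL$ generates $D(\s)$.}
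\end{equation}
Indeed, $X$ is a sum of shifts of irreducible representations of the subgroup generated by the compact subgroups of $G_b(E)$. So $X\otimes\cL$ is a sum of shifts of Bernstein's projective generator \cite[Ch.~VI]{Ren}.

\subsection{Contractible maps}
Call a map $f$ \emph{contractible} if $f^*$ is fully faithful after every base change. This property is v-local on the target. Towers of torsors under vector groups are contractible. If $f$ is contractible, then $g$ is contractible if and only if $g\circ f$ is.

\begin{lem}\label{lem:contr}
Let $g:\cP\to S$ be a contractible group or Picard stack.
\begin{enumerate}
\item If $f:Y\to Y'$ is a $\cP$-torsor over an $S$-stack $Y'$, then $f_!\one$ is the pull-back of $g_!\one$.
\item If $\cP$ is a group and $Z\to S$ is a gerbe locally isomorphic to $[S/\cP]$, then pull-back is an equivalence $D(S)\to D(Z)$.
\end{enumerate}
\end{lem}
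\begin{proof}
The two objects in (1) become isomorphic after applying $f^*$, because $Y\times_{Y'}Y=Y\times_S\cP$, and $f^*$ is fully faithful. In (2) we may assume by descent that there is a section. Pull-back along it is fully faithful and is left inverse to $D(S)\to D(Z)$.
\end{proof}

In particular, an equivariant object on an orbit of a unipotent positive loop group is constant. The $\ell$-adic version of the next lemma is close to results of \cite{HI}.

\begin{lem}\label{lem:unip}
Let $H=M\ltimes U$, where $M$ is reductive and some central cocharacter of $M$ has positive weights on $U$. Let $U_0\subset U$ be normal in $H$, and consider $q:\Bun_H\to\Bun_{H/U_0}$. Over each stratum $\Bun_M^b$, the object $q_!\one$ is the pull-back of $\eta\otimes\one(r)[2r]$, for some $r\in\Z$ and some unramified character $\eta$ of $M_b(E)$.
\end{lem}
\begin{proof}
Filtering $U_0$ by weights, we may assume that it is a representation of $H/U=M$. Then $q$ is a torsor under the Picard stack $\cP(\cE)$ of torsors under the associated vector bundle $\cE$. By Lemma~\ref{lem:contr}, it suffices to show that $\cP(\cE)$ is contractible over the stratum, and to compute its $R\Gamma_c$ over $C$ together with the action of $\mathrm{Aut}(\cE)$.

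Over $C$ the bundle $\cE$ is a sum of stable bundles. Each is the direct image of some $\cO(n)$ from the curve for an unramified extension $E'/E$. For every $n$, the inclusion $\cO(n)\to\cO(n+1)$ makes $\cP(\cO(n))$ an $E'^\times$-equivariant $\mathbb A^1$-torsor over $\cP(\cO(n+1))$. The stack $\cP(\cO)=[*/E']$ is contractible, and its $R\Gamma_c$ is $\one$, with $E'^\times$ acting through the modulus of Haar measure. Hence each $\cP(\cO(n))$ is contractible, and its $R\Gamma_c$ is some $\one(r)[2r]$ with trivial action of $\cO_{E'}^\times$. Finally, a character of $\pi_0\mathrm{Aut}(\cE)=\prod\mathrm{GL}_m(D)$ factors through the reduced norms, and $\cO_{E'}^\times\subset D^\times$ maps onto $\cO_E^\times$. So the character is unramified.
\end{proof}

Apply this to the Harder--Narasimhan parabolic of $b$. It shows that, up to a shift and a Tate twist, $\langle i_{b!}A,F\rangle$ is the homology of $G_b(E)$ with coefficients in an unramified twist of $A\otimes i_b^*F$. Hence
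\begin{equation}\label{eq:pair}
\text{$D(\s)$ pairs nondegenerately with $D(\s^\vee)$, and trivially with all other blocks.}
\end{equation}

\subsection{Tate kernels}
In this subsection we work over $C$. Let $I\subset L^+G$ be the preimage of a Borel subgroup containing $T$. The following is a gallery argument in the style of Deodhar; compare \cite{CHS}.

\begin{lem}\label{lem:gallery}
Let $M\ltimes N$ be a parabolic subgroup, and let $O\subset\Gr_G$ be an $I$-orbit. Then $R\Gamma_c(O\cap LN\cdot t^\mu,\one)$ is Tate for every $\mu$.
\end{lem}
\begin{proof}
Let $I_M$ be the pro-unipotent radical of $I\cap LM$, and put $\mathbf I=I_M\ltimes LN$. For each affine root $a$, one of the root subgroups $U_{\pm a}$ lies in $\mathbf I$. Call an object on $LG/I$ \emph{good} if it is equivariant under the root subgroups in $\mathbf I$ and has Tate stalks at the $T$-fixed points. The orbit $Z=\mathbf I\,t^\mu\subset\Gr_G$ is locally closed \cite[\S VI.3]{FS}. The extension by zero $F_0$ of $\one$ from its preimage in $LG/I$ is good.

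Let $\pi_s$ be the $\mathbb P^1$-fibration attached to a simple affine reflection $s$, and let $F$ be good. The fibre of $\pi_s$ through a fixed point is the union of a fixed point and an affine line. This line is the orbit of the other fixed point under a root subgroup in $\mathbf I$. So $F$ is constant on it, and $\pi_s^*\pi_{s!}F$ is good. Therefore the fibre of $\pi_s^*\pi_{s!}F\to F$ is good. Its stalk at $y$ is the integral of $F$ over the points in position $s$ relative to $y$.

Now $O$ is the isomorphic image of a Schubert cell in $LG/I$. Iterating along a reduced word for this cell, starting from $F_0$, we find that $R\Gamma_c(O\cap Z,\one)$ is Tate. The projection $O\cap Z\to I_Mt^\mu$ is $I_M$-equivariant, so the direct image of $\one$ is constant on the affine space $I_Mt^\mu$. Its stalk at $t^\mu$ is the object in the statement.
\end{proof}

\begin{lem}\label{lem:satake}
Over $C$, every Tate kernel is built from Satake sheaves.
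\end{lem}
\begin{proof}
By induction on the support, it suffices to show that an object $F$ with Tate stalk on one Schubert cell of $\Hck_G$ is built from $\one$. By Lemma~\ref{lem:contr} we may replace the cell by the classifying stack of a connected reductive group $M$. Let $s$ be its universal torsor. Then $F$ is the colimit of the bar complex with terms $(s_!s^!)^{n}F$. These terms are built from $s_!\one$, because the motive of $M$ is Tate. Now factor $s$ through the classifying stack of a Borel subgroup. The first map is a tower of torsors under $\mathbb G_m$ and under line bundles. To the second the Leray--Hirsch theorem applies, since the rational Chow ring of a flag variety is generated by Chern classes of equivariant line bundles. So $s_!\one$ is built from $\one$.
\end{proof}

\section{Motives of local Shimura varieties}\label{s:statements}
\subsection{The numerical realisation}
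Let $\Num$ be the category of numerical motives over $k$ with complex coefficients. It is semisimple \cite{Jan} and graded by weight \cite{KM}. So it is the category of representations of a pro-reductive group $\mathbb G$, with odd weights placed in odd parity. Let $\Gamma\subset\mathbb G$ be the identity component of the kernel of the Tate character.

Choose a maximal pro-torus of $\Gamma$. Its character group is countable and torsion-free, and we embed it in $\CC$. Every numerical motive then becomes a $\CC$-graded super vector space. The word \emph{degree}, applied to motives and sheaves, always refers to this grading. Let $\mathcal V$ be the derived category of $\CC$-graded super vector spaces. The weight complex functor \cite{Bon}, which is symmetric monoidal \cite{Aok}, gives a colimit-preserving symmetric monoidal functor
\[\nu:\cM\longrightarrow\Ind K^b(\Num)\longrightarrow\mathcal V.\]
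It trivialises the Tate twist.

Let $R_\ell:\cM\to D(\CC)$ be the colimit-preserving $\ell$-adic realisation, made $\CC$-linear by $\iota$. For $\ell=p$ we take the rigid realisation, and $\iota$ identifies an algebraic closure of $W(k)[1/p]$ with $\CC$. Call a motive \emph{bounded} if it lies in the localising subcategory generated by a single compact object.

\begin{prop}\label{prop:num}
For $a\in\CC$, let $\cM_a$ be the full subcategory of bounded motives $\mathsf M$ such that $\nu(\mathsf M)$ is concentrated in degree $a$. The restriction of $H^i\circ R_\ell$ to $\cM_a$ is independent of $(\ell,\iota)$, up to a natural isomorphism compatible with Tate twists. If $\mathsf M$ is bounded and $\nu(\mathsf M)=0$, then $R_\ell(\mathsf M)=0$.
\end{prop}
This is proved in \S\ref{s:num}.

\subsection{Normalisations}
Put $\cD_G=D(\Bun_G)\otimes_\cM\mathcal V$. All the functors introduced above are $\cM$-linear, so they act on these categories. For $F\in\cD_G$ we decompose $i_b^*F=\bigoplus F^c_\s$ according to the block $\s$ and the degree $c$. We call the $F_\s^c$ the \emph{pieces} of $F$, and view them in $\cD_G$ via $i_{b!}$. By excision, $F$ is built from its pieces.

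\begin{defn}
Let $\Phi:\cD_M\to\cD_L$ be $\mathcal V$-linear and colimit-preserving. We say that $\s\xrightarrow{a}\s'$ is an \emph{arrow} of $\Phi$ if $(\Phi A)^a_{\s'}\neq0$ for some $A\in D(\s)$, placed in degree $0$. A \emph{Hecke arrow} is an arrow of $\bar T_\cK$ for some Tate kernel $\cK$.

A \emph{normalisation} is a function $\chi$ from blocks to $\CC\cup\{\infty\}$, where $-\infty=\infty=\infty+a$. An object $F$ has \emph{type} $t\in\CC\cup\{\infty\}$ if $c-\chi(\s)=t$ whenever $F^c_\s\ne0$. The functor $\Phi$ is \emph{homogeneous} if it preserves each type. Equivalently, $\chi(\s')=\chi(\s)+a$ for every arrow $\s\xrightarrow{a}\s'$ of $\Phi$.
\end{defn}

Composites of homogeneous functors, and functors built from them, are homogeneous. By \eqref{eq:pair},
\begin{equation}\label{eq:transp}
\s\xrightarrow{a}\s'\text{ is an arrow of }\Phi\iff \s'^\vee\xrightarrow{a}\s^\vee\text{ is an arrow of its transpose.}
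\end{equation}

\subsection{Main statements}\label{ss:main}
\begin{thm}\label{thm:chi}
There is a normalisation $\chi$ on the blocks of all Levi subgroups of $G$ with the following properties.
\begin{enumerate}
\item[(a)] It is $W_0$-invariant, and $\chi(\s^\vee)=-\chi(\s)$.
\item[(b)] The functors $\Eis$ and $\CT$ between Levi subgroups are homogeneous.
\item[(c)] For every Tate kernel $\cK$ for a Levi subgroup, $\bar T_\cK$ is homogeneous.
\item[(d)] If $\s$ has elliptic support, then $\chi(\s)\ne\infty$.
\item[(e)] If $\chi$ takes the value $\infty$, then some Levi subgroup has a non-elliptic supercuspidal block which is joined by Hecke arrows only to supercuspidal blocks.
\end{enumerate}
\end{thm}

Let $b\in B(G)$ be basic, let $b'\in B(G)$ be arbitrary, and let $\mu$ be any conjugacy class of cocharacters. For $K\subset G_b(E)$ compact open, form over the reflex field of $\mu$ the motive
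\[\mathsf M_K=i_{b'}^*\,T_{\cS_\mu}\,i_{b!}\big(\cind_K^{G_b(E)}\one\big).\]
By (M2) and (M3) it is an object of $\cM$ with an action of $G_{b'}(E)\times\WD$. By base change it is $R\Gamma_c(\Sht_K,\cS_\mu)$, where $\Sht_K$ is the space of modifications from $\cE_b$ to $\cE_{b'}$ bounded by $\mu$, modulo $K$. When $\mu$ is minuscule, $\Sht_K$ is a local Shimura variety for $G_b$ and $\cS_\mu$ is a shift of $\one$. Ignoring this shift, put
\[H^i_\ell=\varinjlim_K H^i(R_\ell\,\mathsf M_K).\]
For $\ell\ne p$ this is the usual compactly supported cohomology. Indeed, the motivic and \'etale formalisms agree with torsion coefficients \cite[\S2]{Sch2}, and in both of them the cohomology is the colimit over relatively compact open subsets. For $\ell=p$ it is the definition of Hyodo--Kato cohomology given in \cite{BGV}, where it is compared with de Rham cohomology.

\begin{thm}\label{thm:main}
Let $\s$ be a Bernstein component of $G_b(E)$ or of $G_{b'}(E)$. Assume that $\s$ has elliptic support, or that $G$ is $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{SO}_{2n+1}$ or $\mathrm{GSp}_4$. Then for every $i$ the $\s$-part of the representation $H^i_\ell$ of $G_b(E)\times G_{b'}(E)\times\WD$ is independent of $(\ell,\iota)$ up to isomorphism.
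\end{thm}

Every parameter of a torus is elliptic. If $b=1$ and $K$ contains a pro-$p$ Iwahori subgroup, then $\cind_K^{G(E)}\one$ lies in the components induced from characters of $T(E)$. This gives the last assertion of the theorem in the introduction.

\section{Constant terms of Hecke operators and of Eisenstein series}\label{s:CT}
\subsection{Jacquet modules and Hecke operators}
\begin{lem}\label{lem:jacquet}
For every induced block $\s$ of $G$, there are a proper parabolic $Q$ and a block $\ft$ of its Levi factor such that, for all $F\in\cD_G$ and all $c$,
\[F_\s^c\ne0\iff(\CT_QF)^c_\ft\ne0.\]
We then say that $(Q,\ft)$ \emph{detects} $\s$. One can choose $(Q,\ft)$ so that $(Q,\ft^\vee)$ detects $\s^\vee$, and so that $\ft$ is elliptic if $\s$ has elliptic support.
\end{lem}
\begin{proof}
Let $\s$ be the component of $G_b(E)$ with supercuspidal support $(L_0,\sigma)$. Since $G$ is quasi-split, $b$ comes from a basic element $b_L$ of a proper Levi subgroup $L$ with $L_{b_L}=L_0$. Let $\ft$ be the block of $\sigma$. Choose $Q=L\ltimes N$ so that the bundle attached to $b_L$ and $\mathrm{Lie}\,N$ has slopes $\geq0$. Over the stratum of $b_L$, the stack $\Bun_Q$ is then the classifying stack of an extension of a parabolic subgroup $Q_0(E)\subset G_b(E)$ by positive Banach--Colmez spaces. By Lemma~\ref{lem:unip}, the restriction of $\CT_QF$ to this stratum is the Jacquet module of $i_b^*F$ along $Q_0$, up to a shift and an unramified twist. The $\ft$-component of the Jacquet functor is exact, vanishes on the blocks other than $\s$, and is faithful on $\s$ \cite[Ch.~VI]{Ren}.
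\end{proof}

\begin{prop}\label{prop:filt}
Let $P=M\ltimes N$ be a parabolic, and let $\cK$ be a Tate kernel for $G$. Let $\cK_P$ be obtained by restricting $\cK$ to $\Gr_P$ and applying $!$-pushforward to $\Gr_M$. Then $\cK_P$ is a Tate kernel for $M$. The functor $\CT_P\circ T_\cK$ has a finite filtration with graded pieces $T_{\cK'}\circ\CT_P$, where $\cK'$ runs over the restrictions of $\cK_P$ to connected components.
\end{prop}
\begin{proof}
The object $\cK_P$ is $L^+P$-equivariant, so it descends to $\Hck_M$ by Lemma~\ref{lem:contr}. It is Tate by Lemma~\ref{lem:gallery}, since $\cK$ is constant with Tate value on each Iwahori orbit.

The composite functor is given by the stack of modifications $\cE\dashrightarrow\cE'$ together with a $P$-reduction of $\cE'$. The components of $\Gr_P$ stratify $\Gr_G$, and finitely many of them meet the support of $\cK$ \cite[\S VI.3]{FS}. The corresponding strata classify modifications $\cE_P\dashrightarrow\cE'_P$ of $P$-bundles. First integrate along the map which remembers only $\cE_P$ and $\cE_M\dashrightarrow\cE_M'$. This map is a twist of $\Gr_P\to\Gr_M$, so the integral replaces $\cK$ by $\cK'$. By base change, what remains is $T_{\cK'}\circ\CT_P$.
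\end{proof}

\subsection{The geometric lemma}
Let $\mathrm{Conf}_n\subset(\Div^1)^n$ be the locus of distinct points $x_1,\dots,x_n$, where $n\geq0$. For a Levi subgroup $M'$, call an endofunctor of $D(\Bun_{M'})$ \emph{elementary} if it is the composite of the following four operations:
\begin{itemize}
\item Hecke operators with Tate kernels and legs $x_1,\dots,x_n$;
\item a functor $i_{\beta!}(\eta\otimes i_\beta^*(-))$, where $\beta\in B(M')$ and $\eta$ is an unramified character;
\item further Hecke operators with Tate kernels and the same legs;
\item $!$-pushforward along $\mathrm{Conf}_n$.
\end{itemize}

\begin{prop}\label{prop:geom}
Let $P=M\ltimes N_P$ and $Q=L\ltimes N_Q$ be parabolic subgroups. After restriction to a stratum of $\Bun_M$ and a stratum of $\Bun_L$, the functor $\CT_Q\circ\Eis_P$ is built from the restrictions of functors
\[w^{-1}\circ\Eis_{{}^wL\cap P}\circ\Phi\circ\CT_{M\cap{}^wQ},\]
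where $w\in W_0$ and $\Phi$ is an elementary endofunctor for $M\cap{}^wL$.
\end{prop}
\begin{proof}
The functor is given by the correspondence $\cY=\Bun_P\times_{\Bun_G}\Bun_Q$ with the constant sheaf. We work over the two fixed strata throughout.

\emph{Step 1: the generic relative position.} An $S$-point of $\cY$ is a map $X_S\to[P\backslash G/Q]$. It factors through a given closed union of double cosets if and only if a certain section of a vector bundle vanishes, which is a closed condition on $S$. So $\cY$ has a finite stratification by the relative position at the generic points of the geometric fibres of $X_S$. These fibres are geometrically irreducible over $E$. Hence only Galois-stable double cosets occur, and these are represented in $W_0$. Conjugating $Q$, we need only treat the stratum $\cY_1$ of $PQ$.

Put $M'=M\cap L$ and $H=P\cap Q=M'\ltimes U$. The groups
\[P'=HN_P=M'\ltimes N'\qquad\text{and}\qquad Q'=HN_Q=M'\ltimes N''\]
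are parabolic, and $P'\cap Q'=H$. Put also
\[R_1=P'/N_P=M\cap Q=M'\ltimes U_1,\qquad R_2=Q'/N_Q=L\cap P=M'\ltimes U_2.\]
With $U_0=N_P\cap N_Q$ we have $H/U_0=R_1\times_{M'}R_2$.

\emph{Step 2: passage to $P'$ and $Q'$.} Let $\cZ\subset\Bun_{P'}\times_{\Bun_G}\Bun_{Q'}$ be the stratum of $P'Q'$. The geometric points of both $\cZ$ and $\cY_1$ are $G$-bundles with a generic reduction to $H$. We claim that $\cY_1$ is stratified by open and closed substacks of $\cZ$.

Write $P'$ as the stabiliser of a line in a representation $V$ of $G$. This line defines a $(P\times Q)$-equivariant line subbundle of $V\otimes\cO$ over $PQ=(P\times Q)/H$. The closure $\overline{PQ}$ is affine, so there is an equivariant map $V_1\otimes\cO\to V\otimes\cO$ on it whose image over $PQ$ is this subbundle. For $S\to\cY_1$ we obtain a map $f:\cE_1\to\cE$ of vector bundles on $X_S$, of generic rank one on each geometric fibre. The saturation of its image on a fibre is the line defining the $P'$-reduction. Let $m$ be the degree of this line bundle. It is bounded below, because the slopes of $\cE_1$ are bounded below over our fixed strata.

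For $m_0\in\Z$, consider the nonzero maps $g:\cO(m_0)\to\cE$ with $g\wedge f=0$, up to $E^\times$. They form a closed subspace of a projectivised Banach--Colmez space, which is proper over $S$ \cite[Proposition~II.2.16]{FS}. The image in $S$ is the locus $m\geq m_0$, which is therefore closed. Over the locus $m=m_0$ the projection is proper and bijective on geometric points, so it is an isomorphism. Thus the $P'$-reductions form a family over that locus, and the family is unique. Conversely, $m$ is locally constant on $\cZ$. Arguing in the same way for $Q'$, we get the claim. So we may replace $\cY_1$ by an open and closed substack of $\cZ$, and hence by $\cZ$.

\emph{Step 3: labelling the points of degeneration.} Let $\lambda$ be a character of $M'$ which is regular and dominant for $Q'$. Let $v$ span the $Q'$-stable line in the corresponding irreducible representation of $G$, and let $v^*$ be the coordinate along $v$ in the weight decomposition. The function $\phi(g)=v^*(gv)$ equals $\lambda(m)$ on $N'mN''$, so it is $(P'\times Q')$-semi-invariant on $\overline{P'Q'}$. Its nonvanishing locus in $G$ is the big cell of $Q'$, in which $P'Q'$ is closed. Therefore $P'Q'$ is exactly the locus $\phi\ne0$ in $\overline{P'Q'}$.

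The divisor of $\phi$ gives a map $\cZ\to\bigsqcup_d\Div^d$. The map $(\Div^1)^d\to\Div^d$ is proper, and its geometric fibres are orbits of the symmetric group \cite{Far}. So $\one$ is a direct summand of the direct image of $\one$. Stratifying $(\Div^1)^d$ by diagonals, we may replace $\cZ$ by the stack $\cZ'$ of pairs consisting of a point of $\cZ$ and a point $(x_i)\in\mathrm{Conf}_n$ such that the divisor is $\sum d_ix_i$. Here the integers $d_i\geq1$ are fixed. Away from the $x_i$, the two reductions come from a reduction to $H$.

\emph{Step 4: a canonical $H$-bundle.} Choose a central cocharacter $\gamma$ of $M'$, defined over $E$, with positive weights on $N'$. Then $t^\gamma L^+P't^{-\gamma}\subset L^+P'$. So a $P'$-bundle $\cE_{P'}$ has a well-defined modification $\cE_{P'}^+$ at the $x_i$, obtained by replacing a local trivialisation $e$ by $e\,t^{-\gamma}$.

In the trivialisation $e$, the $H$-reduction near $x_i$ is a loop in the affine space $P'/H$, whose coordinates have positive $\gamma$-weights. After multiplication by a fixed power of $\phi$, these coordinates extend to $\overline{P'Q'}$. So the order of their poles is bounded in terms of $d_i$. Replace $\gamma$ by a large multiple. Then the $H$-reduction extends to a reduction $\cE_H$ of $\cE^+_{P'}$ on the whole curve.

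The original point is recovered from $\cE_H$ by Beauville--Laszlo gluing. The bundle $\cE_{P'}$ is given at each $x_i$ by a point of $O=L^+P'\cdot t^\gamma$. This orbit embeds in $\Gr_G$, where it is an Iwahori orbit for any Borel subgroup of $P'$ containing $T$. The $Q'$-bundle is given by a lift of that point to $\Gr_{Q'}$. Let $Y_i\subset O\times_{\Gr_G}\Gr_{Q'}$ be the open and closed part where $\phi$ has order $d_i$. We have shown that
\begin{equation}\label{eq:Z}
\cZ'=\{(\cE_H,(x_i),(y_i)):\ y_i\text{ is a point of the twist of $Y_i$ by $\cE_H$ at }x_i\}.
\end{equation}

The image of $Y_i$ in $\Gr_{R_1}$ lies in $O_1=L^+R_1\cdot t^\gamma$. Its image in $\Gr_{R_2}$ consists of points $um$, where $u\in LU_2$ and $m\in LM'$ have poles of bounded order. Replacing $\gamma$ by $(j+1)\gamma$ replaces $Y_i$ by $L^+H\cdot t^{j\gamma}Y_i$, and $\gamma$ has positive weights on $U_2\subset N'$. So, after enlarging $\gamma$ once more, we may assume for all these points that
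\begin{equation}\label{eq:pos}
u\in L^+U_2\qquad\text{and}\qquad m\,L^+U_2\,m^{-1}\subset L^+U_2.
\end{equation}
Stratify each $Y_i$ by the finitely many Schubert cells $\Gr_{M',\mu_i}$ containing $m$, grouping Galois conjugate cells together. Replace $Y_i$ and $\cZ'$ by one stratum. Then $Y_i$ maps to $O_1\times O_{2,i}$, where $O_{2,i}=L^+U_2\cdot\Gr_{M',\mu_i}\subset\Gr_{R_2}$.

\emph{Step 5: integration.} Define $\cW$ as in \eqref{eq:Z}, with $H/U_0$ in place of $H$ and $O_1\times O_{2,i}$ in place of $Y_i$. An $H/U_0$-bundle is a pair $(\cE^+_{R_1},\cE^+_{R_2})$ with a common $M'$-bundle $\cE^+_{M'}$. The points of $O_1$ and $O_{2,i}$ define modifications $\cE_{R_1}$ and $\cE_{R_2}$ of this pair. As in Step~4, $\cE_{R_1}^+$ is determined by $\cE_{R_1}$, which is arbitrary. By \eqref{eq:pos}, $\cE_{R_2}^+$ is likewise determined by an arbitrary $\cE_{R_2}$ together with the modification $\cE^+_{M'}$ of its $M'$-bundle. Thus $\cW$ classifies $(x_i)$, $\cE_{R_1}$ and $\cE_{R_2}$, together with modifications
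\[\cE_{R_1}/U_1\dashrightarrow\cE^+_{M'}\dashrightarrow\cE_{R_2}/U_2\]
of types $-\gamma$ and $\mu_i$ at $x_i$. The map from $\cZ'$ to $\Bun_M\times\Bun_L$ factors through
\[\cZ'\longrightarrow\cW\times_{\Bun_{H/U_0}}\Bun_H\longrightarrow\cW.\]

The first map is the twist of the product of the $L^+H$-equivariant maps $Y_i\to O_1\times O_{2,i}$. The group $L^+U$ acts transitively on the fibres of $O_1\times O_{2,i}\to\Gr_{M',\mu_i}$, and its stabilisers are iterated extensions of vector groups. By Lemma~\ref{lem:contr}, the direct image of $\one$ from $Y_i$ is therefore the pull-back of a kernel $\cK_i$ for $M'$. Up to a twist and a shift, the stalk of $\cK_i$ at $t^{\mu_i}$ is $R\Gamma_c(O\cap LN''\cdot t^{\mu_i},\one)$. So $\cK_i$ is Tate by Lemma~\ref{lem:gallery}.

For the second map, stratify by the isomorphism class $\beta$ of $\cE^+_{M'}$. By Lemma~\ref{lem:unip}, the direct image of $\one$ is then an unramified character $\eta$, up to a twist and a shift. By base change and the projection formula, the resulting functor is $\Eis_{R_2}\circ\Phi\circ\CT_{R_1}$. Here $\Phi$ is the elementary functor formed from the central modifications of type $-\gamma$, the pair $(\beta,\eta)$, and the kernels $\cK_i$.
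\end{proof}

\section{Construction of the normalisation}\label{s:induction}
\subsection{Elliptic blocks}
\begin{lem}\label{lem:ell}
\begin{enumerate}
\item If one end of a Hecke arrow is elliptic, then so is the other.
\item For every proper parabolic $P$, the functor $\CT_P$ vanishes on elliptic blocks of $\cD_G$.
\item There is a $\CC$-valued function $\chi$ on elliptic blocks such that $\chi(\s')=\chi(\s)+a$ for every Hecke arrow $\s\xrightarrow{a}\s'$ between them.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:satake}, the Hecke arrows are the arrows of the functors $T_V$. Let $\s$ be elliptic. Since $T_V$ commutes with tensoring by $\cL$, \eqref{eq:gen} gives:
\begin{equation}\label{eq:cons}
\text{if $\s\xrightarrow{a}\s'$ is an arrow of $T_V$, then $(T_VX)^a_{\s'}\neq0$ for all nonzero $X\in D(\s)$.}
\end{equation}
Fix an irreducible representation $\pi$ in $\s$, with parameter $\varphi$.

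(1) The maximal ideal of $\varphi$ in $\cO(Z^1)^{\widehat G}$ kills $\pi$, hence it kills $T_V\pi$. It generates the unit ideal in the Bernstein centre of $\s'$ unless some member of $\s'$ has parameter $\varphi$, and in that case $\s'$ is elliptic. This settles the arrows leaving $\s$. For the arrows entering $\s$, use \eqref{eq:transp}.

(2) Write $P=M\ltimes N$. For an $M$-bundle, let $e\in\Z$ be the degree of the vector bundle attached to $\mathrm{Lie}\,N$. A $P$-reduction of a semistable bundle has $e\leq0$. So by (1), $\CT_P(\bar T_\cK\pi)$ is supported where $e\leq0$, for every Tate kernel $\cK$. Suppose that $\CT_P\pi\ne0$, and let $e_0$ be the largest value of $e$ on its support.

Let $\gamma$ be a central cocharacter of $M$ over $E$ with positive weights on $N$. Choose $\mu=\pm j\gamma$ so that the modification of $M$-bundles of type $\mu$ raises $e$ by some $e_1>-e_0$. Let $\cK$ be the extension by zero of $\one$ from the cell $\Gr_{G,\mu}$. The cells in the support of $\cK_P$ are indexed by points of the convex hull of the Weyl orbit of $\mu$. All of them except $\{t^\mu\}$ raise $e$ by less than $e_1$. The stalk of $\cK_P$ at $t^\mu$ is invertible, since $\Gr_{G,\mu}\cap LN\cdot t^\mu$ is an affine space or a point. By Proposition~\ref{prop:filt}, $\CT_P(\bar T_\cK\pi)$ is nonzero where $e=e_0+e_1>0$, a contradiction. So $\CT_P\pi=0$, and (2) follows from \eqref{eq:gen}.

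(3) The semistable locus is the disjoint union of the basic strata. So by (1), $T_VX$ is the direct sum of its pieces for $X\in D(\s)$. Hence by \eqref{eq:cons}, Hecke arrows $\s\xrightarrow{a}\s'\xrightarrow{a'}\s''$ yield a Hecke arrow $\s\xrightarrow{a+a'}\s''$. As $T_{V^\vee}$ is adjoint to $T_V$, an arrow $\s\xrightarrow{a}\s'$ also yields an arrow $\s'\xrightarrow{-a}\s$. It therefore suffices to prove that every loop $\s\xrightarrow{a}\s$ has $a=0$. The degrees of loops form a subgroup of $\CC$, so it is enough to show that there are only finitely many.

Let $S_\varphi$ be the centraliser of $\varphi$, and put $Z=Z(\widehat G)^{W_E}$. The group $S_\varphi/Z$ is finite. Choose a representation $V_0$ of $\widehat G/Z$ containing all irreducible representations of $S_\varphi/Z$. Suppose that $V$ is irreducible and $T_V$ has a loop at $\s$. Then $T_V$ preserves a connected component of $\Bun_G$, so $Z$ acts trivially on $V$. Hence the identity of $V$ factors $S_\varphi$-equivariantly through some $V_0^n$. The orbit of $\varphi$ is closed and $\widehat G$ is reductive, so this factorisation extends to $\widehat G$-equivariant maps
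\[V\otimes\cO\longrightarrow V_0^n\otimes\cO\longrightarrow V\otimes\cO\]
on $Z^1$. The determinant of the composite is an invariant function with value $1$ at $\varphi$. By Cramer's rule, the composite acts invertibly on $T_V\pi$. Thus $T_V\pi$ is a retract of $(T_{V_0}\pi)^n$. Finally, $T_{V_0}$ sends a projective generator of $\s$ to a compact object, so only finitely many degrees occur in $T_{V_0}\pi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chi}}
We use induction on the dimension of the Levi subgroup, treating conjugate subgroups together. So assume that $\chi$ has been constructed on the proper Levi subgroups of $G$. Below, $P$ and $Q$ denote proper parabolic subgroups.

\emph{Step 1: $\CT_Q\circ\Eis_P$ is homogeneous.} By Proposition~\ref{prop:geom} and the induction hypothesis, it suffices to treat an elementary functor for a proper Levi subgroup $M'$. Iterated Hecke operators produce objects of $\cD_{M'}$ with several commuting Weil--Deligne actions, and they preserve the type of the underlying object. So do the functors $i_{\beta!}(\eta\otimes i_\beta^*(-))$. By (M3), so do restriction to partial diagonals and $R\Gamma_c(\Div^1,-)$. It remains to note that the extension by zero of $\one$ from $\mathrm{Conf}_n$ is built from the constant sheaves on $(\Div^1)^n$ and on its partial diagonals.

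\emph{Step 2: induced blocks.} If $(Q,\ft)$ detects $\s$, put $\chi(\s)=\chi(\ft)$. To see that this is well defined, apply Lemma~\ref{lem:jacquet} to $\s^\vee$ and use \eqref{eq:transp}. We find some $P$, and some $A$ having a type $t$, such that $(\Eis_PA)^c_\s\ne0$ for some $c$. By Step~1, $c-\chi(\ft)=t$ for every pair $(Q,\ft)$ detecting $\s$, and this determines $\chi(\ft)$. By Lemma~\ref{lem:jacquet} we get $\chi(\s^\vee)=-\chi(\s)$, and
\begin{equation}\label{eq:ind}
\text{if every $\CT_QF$ has type $t$, then the induced pieces of $F$ have type $t$.}
\end{equation}

\emph{Step 3: supercuspidal blocks which occur in Eisenstein series.} Call a supercuspidal block \emph{linked} if it receives an arrow of some $\Eis_P$, and \emph{isolated} otherwise. Being linked can be tested after base change to $\Ind K^b(\Num)$, so it is preserved by complex conjugation of the coefficients. A supercuspidal block contains a unitary representation, so its conjugate is its contragredient. Therefore $\s$ is linked if and only if $\s^\vee$ is.

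Let $\ft\xrightarrow{a}\s$ be an arrow of $\Eis_P$ and $\ft'\xrightarrow{a'}\s^\vee$ an arrow of $\Eis_Q$, with $\s$ supercuspidal. We claim that
\begin{equation}\label{eq:link}
\chi(\ft)+a=-(\chi(\ft')+a').
\end{equation}
Choose $A\in D(\ft)$ and $A'\in D(\ft')$ exhibiting these arrows. Their types are $t=-\chi(\ft)$ and $t'=-\chi(\ft')$. There is nothing to prove if both are $\infty$. Put $F=\Eis_P(A\otimes\cL)$ and $F'=\Eis_QA'$. By Step~1, \eqref{eq:pair} and (a), the object
\[\langle F,F'\rangle=\langle\CT_Q\Eis_P(A\otimes\cL),A'\rangle\]
is concentrated in degree $t+t'$ if $t$ and $t'$ are finite, and is zero if exactly one of them is $\infty$.

The basic strata are open, so the direct sum $F_{\mathrm{sc}}$ of the supercuspidal pieces of $F$ maps to $F$. The cone has only induced pieces. By \eqref{eq:ind}, the induced pieces of $F$ and $F'$ have types $t$ and $t'$. So the statement just made about $\langle F,F'\rangle$ also holds for the pairing of the cone with $F'$, and hence for $\langle F_{\mathrm{sc}},F'\rangle$. But the latter has the direct summand
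\[\big\langle(\Eis_PA)^a_\s\otimes\cL,\ (F')^{a'}_{\s^\vee}\big\rangle\]
of degree $a+a'$, which is nonzero by \eqref{eq:gen} and \eqref{eq:pair}. So $t$ and $t'$ are finite and $a+a'=t+t'$. This is \eqref{eq:link}.

For a linked block $\s$, put $\chi(\s)=\chi(\ft)+a$. Since $\s^\vee$ is linked as well, \eqref{eq:link} shows that this is independent of the arrow, and that $\chi(\s^\vee)=-\chi(\s)$. Now every $\Eis_P$ is homogeneous, by Step~1, \eqref{eq:ind} and this definition. By \eqref{eq:transp}, so is every $\CT_P$. On induced and linked blocks, $\chi$ is determined by the homogeneity of the functors $\Eis_P$, so it is $W_0$-invariant there.

\emph{Step 4: isolated blocks.} By \eqref{eq:transp} and \eqref{eq:gen}, the following are equivalent for a supercuspidal block: it is isolated; all $\CT_Q$ vanish on it; all $\CT_Q$ vanish on some nonzero object of it. In particular, elliptic blocks are isolated by Lemma~\ref{lem:ell}(2).

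The functions as in Lemma~\ref{lem:ell}(3), taken on all the conjugate Levi subgroups under consideration, form a nonempty complex affine space. The finite group $W_0\times\Z/2$ acts on it. Here $\Z/2$ sends $\chi$ to $\s\mapsto-\chi(\s^\vee)$, which is legitimate by \eqref{eq:transp}. Define $\chi$ on elliptic blocks to be a fixed point. Put $\chi=\infty$ on all other isolated blocks. Properties (a) and (b) now hold.

\emph{Step 5: Hecke operators.} Let $A\in D(\s)$, let $t$ be its type, and put $F=\bar T_\cK A$ for a Tate kernel $\cK$.

Suppose first that $\s$ is isolated. By Proposition~\ref{prop:filt}, all $\CT_QF$ vanish. So $F$ has no induced pieces and is the direct sum of its supercuspidal pieces. Each of these is killed by all $\CT_Q$, so it lies in an isolated block. Together with \eqref{eq:transp}, this shows that a Hecke arrow with one isolated end has two. By Lemma~\ref{lem:ell}, such an arrow is compatible with $\chi$.

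Suppose next that $\s$ is not isolated. By Proposition~\ref{prop:filt}, (b) and the induction hypothesis, every $\CT_QF$ has type $t$. By \eqref{eq:ind}, so do the induced pieces of $F$. Let $F_1\to F$ be the direct sum of the supercuspidal pieces whose type is not $t$. The cone has type $t$, so $\CT_QF_1$ has type $t$. As $\CT_Q$ is homogeneous, it must kill every summand of $F_1$. These summands therefore lie in isolated blocks, and they vanish by the previous paragraph. So $F$ has type $t$, which proves (c).

Property (d) follows from Steps 2 and 4 and Lemma~\ref{lem:jacquet}. For (e), take a minimal Levi subgroup on which $\chi$ takes the value $\infty$. By Steps 2--4, this happens on a non-elliptic isolated block, and Step~5 applies to it. \qed

\section{Passage to cohomology}\label{s:coh}
We first give a criterion for $\chi$ to be finite everywhere. Consider the following properties of a quasi-split group $L$.
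\begin{enumerate}
\item[(L1)] The refined local Langlands correspondence holds for the inner forms of $L$, with the character identities assumed in \cite{HKW}.
\item[(L2)] Its semisimplification is the correspondence of \cite{FS}.
\item[(L3)] A discrete parameter whose packet on $L(E)$ consists of supercuspidal representations is trivial on $\mathrm{SL}_2$.
\end{enumerate}

\begin{prop}\label{prop:LLC}
If all Levi subgroups of $G$ satisfy {\rm(L1)--(L3)}, then $\chi$ is finite on every block, and the conclusion of Theorem~\ref{thm:main} holds for every $\s$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:LLC}]
By (M2) and (M4), $\mathsf M_K$ is compact in $D(G_{b'}(E))\otimes\cM$. So it is obtained from finitely many objects $(\cind_{K'}\one)\otimes\mathsf N$, with $\mathsf N\in\cM$ compact, by cones and retracts. In particular its underlying motive is bounded.

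Decompose $\mathsf M_K=\bigoplus\mathsf M_K(\s,\s')$ according to the blocks $\s$ of $\cind_K^{G_b(E)}\one$ and the blocks $\s'$ of $G_{b'}(E)$. Suppose that $\chi(\s)$ or $\chi(\s')$ is finite. By Theorem~\ref{thm:chi}(c), $\nu(\mathsf M_K(\s,\s'))$ is concentrated in degree $\chi(\s')-\chi(\s)$ if both are finite, and is zero otherwise. So as $K$ varies, these motives and their Tate twists lie in a single category $\cM_a$. The transition maps, the actions of elements of $G_b(E)$, of $G_{b'}(E)$ and of the Weil group, and the monodromy operator $\mathsf M\to\mathsf M(-1)$ are all morphisms in $\cM_a$. The natural isomorphism of Proposition~\ref{prop:num} commutes with them. As finiteness of $\chi$ is stable under $\s\mapsto\s^\vee$, we conclude that the $\s$-part of $H_\ell^i$ is independent of $(\ell,\iota)$ for every component $\s$ of either group with $\chi(\s)\ne\infty$. By Theorem~\ref{thm:chi}(d), this covers the components with elliptic support.

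Now assume (L1)--(L3), and suppose that $\chi$ takes the value $\infty$. Let $\rho$ be an irreducible representation in a block of a Levi subgroup $L$ as in Theorem~\ref{thm:chi}(e), and let $\varphi$ be its discrete classical parameter. If $\varphi$ were trivial on $\mathrm{SL}_2$, the block would be elliptic by (L2). So by (L3), the packet of $\varphi$ on $L(E)$ contains a discrete series representation $\pi_0$ which is not supercuspidal.

Fix $\ell\ne p$. Let $\mathrm{Mant}_\mu(\rho)$ be the virtual representation of $L(E)$ given by the $\rho$-isotypic Euler characteristic of the tower of shtuka spaces of type $\mu$. By \cite[Theorem~1.0.2]{HKW}, its character agrees on elliptic elements with that of
\[\sum_{\pi}\dim\Hom_{S_\varphi}(\delta_{\pi,\rho},r_\mu)\,\pi.\]
Here $\pi$ runs over the packet, $\delta_{\pi,\rho}$ is a nonzero algebraic representation of $S_\varphi$, and $r_\mu$ is the representation of $\widehat L$ of highest weight $\mu$. Choose $\mu$ so that the coefficient of $\pi_0$ is positive.

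On the other hand, the block of $\rho$ and its contragredient are joined by no Hecke arrow to an induced block. By the last assertion of Proposition~\ref{prop:num}, the corresponding parts of the $\ell$-adic cohomology vanish. So $\mathrm{Mant}_\mu(\rho)$ is a combination of supercuspidal representations. This contradicts the linear independence of discrete series characters on the elliptic set, and proves Proposition~\ref{prop:LLC}.

Finally, a Levi subgroup of one of the groups listed in Theorem~\ref{thm:main} is a product of Weil restrictions of general linear groups and at most one further group from the list. For these groups, (L1) and (L3) are part of the classical local Langlands correspondence; see the accounts and references in \cite{Pen} and, for $\mathrm{GSp}_4$, in \cite{Ham}. Property (L2) is \cite[Theorem~I.9.6]{FS}, \cite[Theorem~6.6.1]{HKW} and \cite[Theorem~II]{DHKZ}. This completes the proof of Theorem~\ref{thm:main}.
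\end{proof}

\section{Digression on numerical motives}\label{s:num}
It remains to prove Proposition~\ref{prop:num}. Fix $(\ell,\iota)$. Let $\cA$ be the category of pure motives over $k$ with complex coefficients modulo homological equivalence for $R_\ell$, and let $H^*$ be its faithful realisation functor. The Hom spaces of $\cA$ are finite-dimensional. The K\"unneth projectors are algebraic \cite{KM}. Hence the numerically trivial endomorphisms of an object form the nilpotent radical of its endomorphism algebra \cite{Jan}. By the splitting theorem of Andr\'e and Kahn \cite{AK}, the projection $\cA\to\Num$ has a symmetric monoidal section $s$, and every object of $\cA$ is isomorphic to one in the image of $s$.

Let $\cA_a\subset\cA$ be the full subcategory of objects whose numerical image is concentrated in degree $a$. The use of invariant theory in the next proof follows an idea of O'Sullivan.

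\begin{lem}\label{lem:homnum}
The functor $\cA_a\to\Num$ is fully faithful.
\end{lem}
\begin{proof}
By duality, it suffices to show that a numerically trivial map $f:\one\to\mathsf N$ with $\mathsf N\in\cA_0$ is zero. We may assume that $\mathsf N=s(\overline{\mathsf N})$ and that it has weight $0$. A maximal pro-torus of the connected pro-reductive group $\Gamma$ acts trivially on $\overline{\mathsf N}$, so $\Gamma$ acts trivially. So does the weight cocharacter. Together they generate the identity component of $\mathbb G$. Hence $\overline{\mathsf N}$ generates the category of representations of a finite group, and $H^*\circ s$ is a fibre functor on this category.

Suppose that $f\ne0$, so that $f$ defines a nonzero vector $v\in H^*(\mathsf N)$. Some invariant homogeneous polynomial of positive degree $m$ for the finite group is nonzero at $v$. Via $s$, it comes from a morphism $g:\mathsf N^{\otimes m}\to\one$ in $\cA$, and $g\circ f^{\otimes m}\ne0$. This is impossible, because the numerically trivial maps form a proper tensor ideal.
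\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:num}]
Let $w(\mathsf M)\in\Ind K^b(\cA)$ be the weight complex of $\mathsf M\in\cM$. For compact $\mathsf M$ there is a weight spectral sequence
\[E_2^{j,n}=H^j\big(H^n(w(\mathsf M))\big)\Longrightarrow H^{j+n}(R_\ell\,\mathsf M),\]
functorial in $\mathsf M$ \cite{Bon}, where $H^n$ is applied termwise. Any finite diagram of compact motives descends to a finite field, and there $E_2^{j,n}$ is pure of weight $n$ for Frobenius \cite{KM}. So the spectral sequence degenerates, and its filtration splits canonically. Passing to filtered colimits, we obtain for all $\mathsf M$ a natural isomorphism, compatible with Tate twists,
\begin{equation}\label{eq:wss}
H^i(R_\ell\,\mathsf M)\cong\bigoplus_{j+n=i}H^j\big(H^n(w(\mathsf M))\big).
\end{equation}

Let $\mathsf M\in\cM_a$. We claim that $w(\mathsf M)$ lies in $\Ind K^b(\cA_a)$. Since $\mathsf M$ is bounded, $w(\mathsf M)$ lies in the localising subcategory generated by a single object $\mathsf P\in\cA$. So we may view it as a complex $X$ of right modules over the finite-dimensional algebra $R=\mathrm{End}(\mathsf P)$. Decompose $\mathsf P$ into indecomposable summands, and let $e\in R$ be the projector onto those lying in $\cA_a$. By Lemma~\ref{lem:homnum} we have $e\,\mathrm{rad}(R)\,e=0$. The numerical image of $X$ is $X\otimes^{\mathbb L}_RR/\mathrm{rad}(R)$. So the hypothesis on $\nu(\mathsf M)$ says that $X\otimes^{\mathbb L}_R\Sigma=0$ for every simple left module $\Sigma$ with $e\Sigma=0$.

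Let $X'$ be the cone of $Xe\otimes_{eRe}eR\to X$. Then $X'\otimes^{\mathbb L}_R\Sigma=0$ for the same modules $\Sigma$, and also $X'\otimes_R^{\mathbb L}Re=X'e=0$. All composition factors of $\mathrm{rad}(R)e$ are killed by $e$, so $X'\otimes_R^{\mathbb L}(Re/\mathrm{rad}(R)e)=0$. Thus $X'\otimes_R^{\mathbb L}\Sigma=0$ for every simple module $\Sigma$. As $R$ has finite length, $X'=0$, which proves the claim.

By Lemma~\ref{lem:homnum}, $\cA_a$ is equivalent to the category $\Num_a$ of numerical motives of degree $a$. Under this equivalence, the restriction of $w$ to $\cM_a$ becomes the numerical weight complex, which does not involve $(\ell,\iota)$. In particular $w(\mathsf M)=0$ if $\nu(\mathsf M)=0$, and then $R_\ell(\mathsf M)=0$ by \eqref{eq:wss}.

It remains to compare the functors $H^*$ on $\Num_a$ for different $(\ell,\iota)$. This category is semisimple, and its simple objects have endomorphism ring $\CC$. A simple object is sent to a vector space placed in its weight, whose dimension is the absolute value of its categorical dimension. So these functors are all isomorphic. The Tate twist permutes the simple objects freely, so the isomorphisms can be chosen to commute with it. We conclude by \eqref{eq:wss}.
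\end{proof}

\end{document}
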